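\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,tikz}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{clfour}{Corollary to Lemma 4}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\newcommand{\mk}[3]{\coordinate (#1) at (#2:1.25); \fill (#1) circle (1.2pt);
\node at (#2:1.58) {\scriptsize $#3$};}

\title{Legendrian isotopy of knots is PSPACE--hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is PSPACE--hard to decide whether two knot fronts are related by Legendrian Reidemeister moves, even when a sequence of ordinary Reidemeister moves between them is supplied. Hence the number of Legendrian moves has no polynomial bound unless $\mathrm{NP}=\mathrm{PSPACE}$. For exchange moves on rectangular diagrams we obtain a superpolynomial lower bound unconditionally.
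\end{abstract}

\maketitle

Reidemeister's theorem turns the comparison of two knots into a search for a finite sequence of moves. How useful this is depends on how long the sequence may have to be, and on how much longer it becomes when one restricts the moves that it may contain.

Both matters have received attention. Trace \cite{Tr} showed that the first Reidemeister move is unnecessary once winding numbers and framings agree. Coward \cite{Co} showed that the moves can be sorted by type, and Gold \cite{Go}, following the closing remark of \cite{Co}, bounded the length of a sorted sequence in terms of an unsorted one. For unrestricted sequences there are the upper bounds of Hass and Lagarias \cite{HL} and of Coward and Lackenby \cite{CL}. Lackenby has proved a polynomial bound, first for the unknot \cite{L1} and then for each link type \cite{L2}. In the other direction, Hass and Nowik \cite{HN} gave a quadratic lower bound, and finding a shortest sequence is NP--hard \cite{MRST}.

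One restriction on the moves gives rise to a knot theory of its own. A Legendrian knot in the standard contact $\mathbb{R}^3$ is described by its \emph{front}, a knot diagram with cusps in place of vertical tangencies, in which the strand of smaller slope always passes over. Two fronts describe Legendrian isotopic knots exactly when they are related by the \emph{Legendrian Reidemeister moves}, which are special cases of the ordinary ones \cite{Sw}. Here the analogue of Trace's theorem is false. Chekanov \cite{Ch} found distinct Legendrian knots with the same knot type, Thurston--Bennequin number and rotation number. Etnyre and Honda \cite{EH} found one whose Thurston--Bennequin number is not maximal and which is nevertheless not \emph{stabilized}, meaning that none of its fronts has a zigzag. Dynnikov and Prasolov \cite{DP2} have shown that Legendrian isotopy is decidable. We know of no earlier lower bound on the complexity of this problem.

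The question taken up here is whether the restriction to Legendrian moves has only a polynomial cost. Our main result says that it does not, unless $\mathrm{NP}=\mathrm{PSPACE}$. The \emph{size} of a front is its number of crossings and cusps.

\begin{thm}\label{thm:1}
It is PSPACE--hard to decide whether two fronts describe Legendrian isotopic knots. This remains so for fronts which have the same Thurston--Bennequin and rotation numbers, and which are given together with a sequence of ordinary Reidemeister moves from one to the other. It is PSPACE--complete to decide whether a front describes a stabilized Legendrian knot.

Consequently, unless $\mathrm{NP}=\mathrm{PSPACE}$, there is no polynomial $p$ such that any two Legendrian isotopic knot fronts of size at most $n$, which differ by at most $n$ ordinary Reidemeister moves, differ by at most $p(n)$ Legendrian ones.
\end{thm}

We shall deduce this from a result about rectangular diagrams of classical knots. Such a diagram is \emph{simplifiable} if exchange moves turn it into one which can be destabilized. Dynnikov \cite{Dy} proved that every rectangular diagram of the unknot with more than two rows is simplifiable. For knots in general his method of simplification is as hard to carry out as it could be.

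\begin{thm}\label{thm:2}
It is PSPACE--complete to decide whether a rectangular diagram of a knot is simplifiable, and also to decide whether two such diagrams are related by exchange moves.

Moreover, there is a constant $c>0$ such that, for infinitely many $n$, some simplifiable rectangular diagram of a knot with $n$ rows needs at least $2^{c\sqrt n}$ exchange moves before it can be destabilized.
\end{thm}

All our knots are oriented. A \emph{rectangular diagram} consists of $n$ horizontal edges, called \emph{rows}, and $n$ vertical edges, called \emph{columns}, no two of them collinear, with the columns passing over the rows. A \emph{line} is a row or a column. The \emph{ends} of a row are the two columns to which it is joined, and the ends of a column are two rows. As usual we work up to cyclic permutation. A diagram is then determined by the ends of its lines, a cyclic order on the rows and a cyclic order on the columns. Two parallel lines \emph{interleave} if their four ends are distinct and alternate in the cyclic order. An \emph{exchange move} transposes two neighbouring parallel lines which have four distinct ends and do not interleave. A line is \emph{short} if its ends are neighbours.

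A \emph{stabilization} replaces a line by two neighbouring lines joined by a new short line. Its inverse, a \emph{destabilization}, is available exactly when $n>2$ and some line is short. There are four \emph{kinds} of stabilization of a row. Indeed, if the knot runs along the row from a column $u$ to a column $u'$, then the new column may be placed in the interval $(u,u')$ or in $(u',u)$, and the new row with an end at $u$ may be the upper or the lower one.

We use the following standard facts, for which see \cite{NT}. Turning a rectangular diagram $R$ through $45$ degrees gives a front of a Legendrian knot $L(R)$, and any front can be converted into such a diagram in polynomial time. Exchange moves preserve the Legendrian isotopy class of $L(R)$. So do two of the four kinds of stabilization, said to be of \emph{type I}. The other two, of \emph{type II}, effect the positive and the negative Legendrian stabilization. Reversing the cyclic order of the columns interchanges the two types. Finally, each of these moves, and each cyclic permutation, is realized by an explicit sequence of polynomially many ordinary Reidemeister moves \cite{HK}.

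The passage from Theorem \ref{thm:2} to Theorem \ref{thm:1} rests on a theorem of Dynnikov and Prasolov \cite{DP1}. It is the only deep topological result that we use.

\begin{prop}[Dynnikov--Prasolov]\label{prop:1}
The Legendrian knot $L(R)$ is stabilized if and only if exchange moves turn $R$ into a diagram which admits a destabilization of type II.
\end{prop}

Our plan is to make exchange moves simulate a walk among the satisfying assignments of a Boolean formula, in which each step, or \emph{flip}, changes the value of one variable. A short line will appear only when a chosen variable has become true. We first express such walks as the reversal of edges in a graph, in the manner of the constraint logic of Hearn and Demaine \cite{HD}.

Fix a formula $\varphi$ in conjunctive normal form, of length $|\varphi|$, and a variable $g$ of $\varphi$. We may assume that no clause contains both a variable and its negation. By repeating a literal if necessary, we may also assume that each clause has at least two entries.

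\begin{dfn}\label{def:1}
The graph $G$ has a node for each literal, a node for each clause, and one further node $*$. For each variable $x$ a \emph{variable edge} joins $x$ to $\neg x$. For each occurrence of a literal in a clause an edge joins the literal to the clause. One last edge joins $g$ to $*$.

An orientation of $G$ is \emph{legal} at a clause if some edge points to that clause. It is legal at a literal if either the variable edge points to that literal or all the other edges there do. It is legal if it is so at every clause and literal. The \emph{assignment} of an orientation makes a literal true when the variable edge points to it.
\end{dfn}

Conversely, given an assignment $s$, let $o(s)$ be the orientation with assignment $s$ in which the edges other than variable edges point away from the true literals and towards the false ones.

\begin{lem}\label{lem:1}
The following hold.
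\begin{enumerate}
\item The assignment of a legal orientation satisfies $\varphi$. It makes $g$ true if the last edge points to $*$.
\item If $s$ satisfies $\varphi$ then $o(s)$ is legal. If $s'$ also satisfies $\varphi$ and differs from $s$ by a flip, then $o(s)$ may be turned into $o(s')$ through legal orientations by reversing one edge at a time.
\end{enumerate}
\end{lem}

\begin{proof}
In a legal orientation, if an edge other than the variable edge points away from a literal then that literal is true. This gives (1). The first part of (2) is immediate. For the second, let $\ell$ be true in $s$ and false in $s'$. Each clause containing $\ell$ contains another literal which is true in both, so we may turn all the edges at $\ell$ towards $\ell$. Then we reverse the variable edge, and finally turn the other edges at $\neg\ell$ away from $\neg\ell$.
\end{proof}

We now build the moving part of our diagram.

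\begin{dfn}\label{def:2}
For each node $v$ and each edge $e$ at $v$ take two rows $a^v_e$ and $b^v_e$. We omit $v$ when it is understood. For each edge $e=uv$ take two columns, one joining $a^u_e$ to $b^v_e$ and the other joining $b^u_e$ to $a^v_e$. Put these two columns side by side at a point $c_e$ of an oriented circle, using different points for different edges. The second ends of $a_e$ and $b_e$ are new columns $A_e$ and $B_e$. They are placed at further distinct points of the circle, as follows.

At a clause, number the edges $1,\ldots,r$ in the cyclic order of the points $c_e$. We require the cyclic order
$$c_1,\ B_2,\ A_1,\ c_2,\ B_3,\ A_2,\ \ldots,\ c_r,\ B_1,\ A_r.$$
At a literal, number the edges $0,\ldots,r$ in the same way, with $0$ the variable edge. We require the cyclic order
$$c_0,\ B_r,\ldots,B_1,\ A_0,\ c_1,\ldots,c_r,\ B_0,\ A_r,\ldots,A_1.$$
At $*$ there is just one edge, and we drop the subscripts. Here we add three columns $P$, $Q$ and $z$, a row $p$ joining $z$ to $P$, and a row $q$ joining $z$ to $Q$. We require the cyclic order
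$$c,\ Q,\ A,\ z,\ B,\ P,$$
with $A,z,B$ side by side.
\end{dfn}

\begin{figure}[ht]
\centering
\begin{tikzpicture}
\begin{scope}
\draw[gray] (0,0) circle (1.25);
\mk{c1}{90}{c_1}\mk{B2}{130}{B_2}\mk{A1}{170}{A_1}
\mk{c2}{210}{c_2}\mk{B3}{250}{B_3}\mk{A2}{290}{A_2}
\mk{c3}{330}{c_3}\mk{B1}{10}{B_1}\mk{A3}{50}{A_3}
\draw[thick] (c1)--(A1) (c2)--(A2) (c3)--(A3);
\draw[thick,dashed] (c1)--(B1) (c2)--(B2) (c3)--(B3);
\end{scope}
\begin{scope}[xshift=4.1cm]
\draw[gray] (0,0) circle (1.25);
\mk{c0}{90}{c_0}\mk{B2}{130}{B_2}\mk{B1}{170}{B_1}
\mk{A0}{210}{A_0}\mk{c1}{250}{c_1}\mk{c2}{290}{c_2}
\mk{B0}{330}{B_0}\mk{A2}{10}{A_2}\mk{A1}{50}{A_1}
\draw[thick] (c0)--(A0) (c1)--(A1) (c2)--(A2);
\draw[thick,dashed] (c0)--(B0) (c1)--(B1) (c2)--(B2);
\end{scope}
\begin{scope}[xshift=8.2cm]
\draw[gray] (0,0) circle (1.25);
\mk{c}{90}{c}\mk{Q}{160}{Q}\mk{A}{240}{A}
\mk{z}{270}{z}\mk{B}{300}{B}\mk{P}{20}{P}
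\draw[thick] (c)--(A);
\draw[thick,dashed] (c)--(B);
\draw[thick,dotted] (z)--(P) (z)--(Q);
\end{scope}
\end{tikzpicture}
\caption{The rows at a clause, at a literal and at $*$, drawn as chords of the circle of columns. The rows $a_i$ are solid and the rows $b_i$ are dashed.}\label{F:1}
\end{figure}

The three patterns are shown in Figure \ref{F:1}. We have not specified the order of the two columns at $c_e$, and we use it to encode an orientation of $G$: the edge $e$ points to $u$ when the column joined to $a^u_e$ comes second. In every pattern $c_i,A_i,B_i$ occur in this cyclic order. Hence
\begin{equation}\label{eq:1}
a^v_i\text{ and }b^v_i\text{ interleave exactly when the edge }i\text{ points away from }v.
\end{equation}
For distinct edges $i,j$ at a node, write $i\Rightarrow j$ if $a_i$ interleaves $b_j$. At a clause the only such relations are $i\Rightarrow i+1$, with indices modulo $r$. At a literal they are $0\Rightarrow j$ and $j\Rightarrow 0$ for $j\geq1$, together with $i\Rightarrow j$ for $1\leq i<j$. At $*$, the row $p$ interleaves $b$ and the row $q$ interleaves $a$. No other two rows at the same node interleave.

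Given an orientation of $G$, call a linear order on the rows at a node $v\neq *$ \emph{admissible} if
\begin{enumerate}
\item $a_i<b_j$ whenever $i\Rightarrow j$, and
\item $b_i<a_i$ whenever the edge $i$ points away from $v$.
\end{enumerate}
Thus it is precisely the interleaving pairs whose order is prescribed. At $*$ the only admissible order is $p<b<a<q$. The obstruction in the next lemma is an alternating cycle, in the sense of the dimension theory of ordered sets \cite{To}.

\begin{lem}\label{lem:2}
Let $v\neq *$. The rows at $v$ have an admissible order if and only if the orientation is legal at $v$. Any two admissible orders are related by transpositions of neighbouring rows which do not interleave.
\end{lem}

\begin{proof}
An admissible order exists unless the prescribed inequalities contain a cycle. Such a cycle alternates between the two sorts of inequality, so it is a cycle of the relation $\Rightarrow$ among the edges pointing away from $v$. At a clause the only cycle of $\Rightarrow$ uses all the edges. At a literal every cycle uses $0$ and another edge, and $0\Rightarrow j\Rightarrow0$ is a cycle for each $j\geq1$. This proves the first claim. For the second, repeatedly transpose a neighbouring pair on which the two orders disagree. Such a pair does not interleave.
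\end{proof}

It remains to complete these lines to a knot, and to stop the different nodes from drifting into one another. A single device does both.

\begin{dfn}\label{def:3}
The lines of Definition \ref{def:2} form disjoint paths, each beginning and ending with a column. Close up each path by a new row, which we call \emph{spare}.

Let $h$ be a sufficiently large multiple of $|\varphi|$ and let $K=2h+1$. Give each line an \emph{address} in $\mathbb{Z}/K$ as follows. The rows at a node share an address, the two columns at each $c_e$ share an address, and the columns $A,z,B$ at $*$ share an address. Apart from this, the addresses of any two parallel lines are at least $20$ apart. The addresses of the columns respect the cyclic order chosen above.

For each $(x,y)\in(\mathbb{Z}/K)^2$ add a \emph{rectangle}, that is, a component made of two columns with addresses $x,x+h$ and two rows with addresses $y,y+h$.

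A \emph{corner} is a pair $(\rho,\kappa)$ consisting of a row and one of its ends, and its address is the pair of their addresses. The corners of rectangles and of spare rows are \emph{free}. If two free corners $(\rho,\kappa)$ and $(\rho',\kappa')$ have the same address and lie on different components, replace them by the free corners $(\rho,\kappa')$ and $(\rho',\kappa)$. This merges the two components. Repeat the operation for as long as possible.
\end{dfn}

At the end there is only one component. Indeed, every component has a free corner, and free corners with the same address lie on the same component. The lines of the rectangles connect the address $(x,y)$ to $(x+h,y)$ and to $(x,y+h)$, and $h$ generates $\mathbb{Z}/K$. We orient this component once and for all.

Merging does not alter the ends of the rows at a node, of the columns at a point $c_e$, or of $z$. Nor does it alter the addresses of the ends of any line. In particular:
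\begin{equation}\label{eq:2}
\text{the ends of any line other than $z$ have addresses at least $20$ apart.}
\end{equation}

Let $o$ be a legal orientation of $G$. We obtain a \emph{standard diagram} for $o$ by ordering the lines according to their addresses, and breaking ties as follows. The lines which came from rectangles go first, in a fixed order. The rows at a node are put in an admissible order, the columns at $c_e$ in the order which encodes $o$, and the columns at $*$ in the order $A,z,B$. This is a rectangular diagram of a knot, with $O(|\varphi|^2)$ rows.

The rows at different nodes occupy disjoint intervals of the cyclic order. It follows that, for an edge $e=uv$,
\begin{equation}\label{eq:3}
\begin{gathered}
\text{the two columns at $c_e$ interleave exactly when}\\
\text{just one of $b^u_e<a^u_e$ and $b^v_e<a^v_e$ holds.}
\end{gathered}
\end{equation}

\begin{lem}\label{lem:3}
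The following hold.
\begin{enumerate}
\item If two legal orientations differ on at most one edge, then any standard diagrams for them are related by exchange moves.
\item If the last edge points to $*$, then three exchange moves make the column $z$ of a standard diagram short.
\end{enumerate}
\end{lem}

\begin{proof}
The rows at a node are consecutive. By Lemma \ref{lem:2}, any two standard diagrams for the same orientation are therefore related by exchange moves. Now suppose that $o$ and $o'$ differ only on $e$, which points to $u$ in $o$ and to $v$ in $o'$. An order at $u$ which is admissible for $o'$ is admissible for $o$, and an order at $v$ which is admissible for $o$ is admissible for $o'$. Take a standard diagram for $o$ with such orders at $u$ and $v$. Then $b^u_e<a^u_e$ and $b^v_e<a^v_e$, so by \eqref{eq:3} we may exchange the columns at $c_e$. The result is a standard diagram for $o'$.

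For (2), note that $a$ and $b$ do not interleave, by \eqref{eq:1}. Neither do $p$ and $a$, or $b$ and $q$. Exchanging these three pairs in turn changes the order $p,b,a,q$ into $a,p,q,b$, and the ends of $z$ are now neighbours.
\end{proof}

The converse is the heart of the matter: arbitrary exchange moves can do no more than this. To state it, unroll both cyclic orders into periodic linear orders. Each line then has one copy for each integer lifting its address, and we call that integer the address of the copy. An exchange move transposes neighbouring copies periodically. Lines which share an address are compared by means of copies with the same integer address. Addresses stay attached to their lines as the moves proceed.

\begin{lem}\label{lem:4}
Let $R_0,\ldots,R_m$ be a sequence of diagrams related by single exchange moves, with $R_0$ standard. Let $o_k$ be the orientation encoded by the columns of $R_k$, and suppose that the last edge points away from $*$ in $o_k$ for all $k<m$. Then every $R_k$ has the following properties.
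\begin{enumerate}
\item[(a)] Two parallel lines whose addresses differ by at least $3$ occur in the order of their addresses, and are not neighbours.
\item[(b)] The order of the rows at each node is admissible for $o_k$.
\item[(c)] At $*$ we have $A<z<B$.
\end{enumerate}
\end{lem}

\begin{proof}
The properties hold for $R_0$, since every address is occupied by lines of rectangles. Suppose that they hold for $R_0,\ldots,R_k$, where $k<m$. By (a) and (c), the cyclic orders of Definition \ref{def:2} are intact in $R_k$, and different nodes occupy disjoint intervals. So our list of the interleaving pairs at each node is valid in $R_k$, and so are \eqref{eq:1} and \eqref{eq:3}.

We first prove (b) for $R_{k+1}$. Each prescribed inequality concerns two rows which interleave in $R_k$. This includes $p<b$, $b<a$ and $a<q$ at $*$, because the last edge points away from $*$. No exchange move can reverse such an inequality. The only other way in which (b) could fail is that the move exchanges the columns at some $c_e$. Suppose that it does, and that $e=uv$ points to $u$ in $o_k$. Then $b^v_e<a^v_e$ by (b), and so $b^u_e<a^u_e$ by \eqref{eq:3}. This is the only new inequality demanded by $o_{k+1}$.

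Next consider (c). The ends of $z$ are $p$ and $q$. The column $A$ has the end $a$, which lies between them, and its other end does not, by (a) and \eqref{eq:2}. So $A$ interleaves $z$ in $R_k$. The same goes for $B$, and (c) therefore holds in $R_{k+1}$.

Finally we prove (a). Call two parallel lines \emph{locked} if the addresses of their four ends are pairwise at least $3$ apart in $\mathbb{Z}/K$, and alternate around $\mathbb{Z}/K$. By (a), locked lines interleave in each of $R_0,\ldots,R_k$. They have therefore never been exchanged, and any copies of them occur in the same order in $R_{k+1}$ as in $R_0$.

Let $\lambda$ be a line other than $z$. By \eqref{eq:2} the addresses of its ends may be written $u$ and $u+d$ with $20\leq d\leq h$. Say that a line parallel to $\lambda$ has \emph{direction} $x$ if its ends have addresses $x$ and $x+h$. The rectangles supply lines of every direction at every address. A line of direction $x$ is locked to $\lambda$ whenever
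$$u+3\leq x\leq u+d-3,$$
and there are at least $15$ such directions. Lines of directions $x$ and $x'$ are locked to one another unless $x'-x$ is within $2$ of one of $0,h,h+1$. For a given $x$ this excludes $11$ values of $x'$.

Now let $\lambda$ and $\lambda'$ be copies of parallel lines other than $z$, with addresses $y$ and $y'\geq y+3$. Choose $\mu$ with address $y+1$ which is locked to $\lambda$. Since $15>11$, we can choose $\mu'$ with address $y+2$ which is locked to both $\mu$ and $\lambda'$. Then
$$\lambda<\mu<\mu'<\lambda'$$
holds in $R_0$, and hence in $R_{k+1}$. This proves (a) for all lines but $z$. It follows for $z$ as well, since by (c) this column lies between two others with the same address.
\end{proof}

\begin{clfour}
Let $s$ satisfy $\varphi$. If $m$ exchange moves turn a standard diagram for $o(s)$ into a diagram with a short line, then at most $m$ flips lead from $s$, through satisfying assignments, to one in which $g$ is true.
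\end{clfour}

\begin{proof}
A diagram satisfying (a) and (b) has no short line. For lines other than $z$ this follows from (a) and \eqref{eq:2}. The ends of $z$ are separated by $a$ on one side and by the rows at other nodes on the other. By Lemma \ref{lem:4}, the last edge must therefore point to $*$ at some stage. Apply the lemma to the sequence up to the first such stage. By (b) and Lemma \ref{lem:2}, all the orientations encountered are legal. Consecutive ones differ on at most one edge, and the result follows from Lemma \ref{lem:1}(1).
\end{proof}

The whole mechanism comes loose as soon as stabilizations are permitted.

\begin{lem}\label{lem:5}
Any two standard diagrams may be turned into the same diagram by stabilizations followed by exchange moves, with equally many stabilizations of each kind being used for the two. These moves can be found in polynomial time.
\end{lem}

\begin{proof}
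At each node other than $*$, stabilize each row $a_i$ as follows. Place a new column $w_i$ just after the two columns at $c_i$. (If an edge receives two new columns, put them in a fixed order.) Replace $a_i$ by a row $a_i'$ from its old end at $c_i$ to $w_i$, and a row $a_i''$ immediately below it from $w_i$ to $A_i$. The kind of this stabilization does not depend on the standard diagram.

Among the rows at the node, $a_i''$ interleaves only those $b_j$ with $i\Rightarrow j$, and it lies below them. The row $a_i'$ interleaves at most $b_i$, and it does so only if the edge $i$ points away from the node, in which case $b_i<a_i'$. The only rows with a common end are the pairs $a_i''<a_i'$. Fix an order in which all the $a_i''$ come first, then all the $b_i$, and then all the $a_i'$. Every pair that cannot be exchanged is already in this order, so we may reach it by exchange moves, as in Lemma \ref{lem:2}.

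After this has been done at every node, we have $b_i<a_i'$ throughout, and $b<a$ at $*$. As in \eqref{eq:3}, the two columns at each $c_e$ do not interleave, and we may put them in a fixed order too. The resulting diagram is independent of the one with which we began.
\end{proof}

We collect what has been proved in one statement.

\begin{prop}\label{prop:2}
Let $s$ and $t$ satisfy $\varphi$, and let $g$ be true in $t$. One can construct in polynomial time rectangular diagrams $R_s$ and $R_t$ of a knot, with $O(|\varphi|^2)$ rows, such that:
\begin{enumerate}
\item If flips lead from $s$ to $t$ through satisfying assignments, then $R_s$ and $R_t$ are related by exchange moves.
\item Exchange moves turn $R_t$ into a diagram admitting a destabilization of type II.
\item If $R_s$ can be destabilized after $m$ exchange moves, then at most $m$ flips lead from $s$, through satisfying assignments, to one in which $g$ is true.
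\item $L(R_s)$ and $L(R_t)$ have the same Thurston--Bennequin and rotation numbers, and a sequence of ordinary Reidemeister moves between their fronts can be found in polynomial time.
\end{enumerate}
\end{prop}

\begin{proof}
Take standard diagrams for $o(s)$ and $o(t)$. Lemmas \ref{lem:1} and \ref{lem:3} give (1), and the Corollary to Lemma 4 gives (3). The last edge points to $*$ in $o(t)$, so Lemma \ref{lem:3} provides a destabilization. If it has type I, reverse the cyclic order of the columns in both diagrams. This gives (2) and disturbs nothing else. The effect of a stabilization on the Thurston--Bennequin and rotation numbers depends only on its kind, so (4) follows from Lemma \ref{lem:5}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Exchange moves preserve the number of rows. Both problems can thus be solved in polynomial space by guessing the moves one at a time, and by Savitch's theorem they lie in PSPACE.

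Gopalan, Kolaitis, Maneva and Papadimitriou \cite{GKMP} proved that the following problem is PSPACE--complete: given a 3--CNF formula $\psi$ and satisfying assignments $s$ and $t$, decide whether flips lead from $s$ to $t$ through satisfying assignments. Given an instance, form $\varphi$ from $\psi$ by adding a new variable $g$ and the clause $\neg g\vee\ell$ for each literal $\ell$ which is true in $t$. Extend $s$ by making $g$ false, and $t$ by making $g$ true. Then $t$ is the only assignment satisfying $\varphi$ in which $g$ is true, and it can be reached from $s$ exactly when the instance is positive. Apply Proposition \ref{prop:2}. If the instance is positive, then $R_s$ is related to $R_t$ by exchange moves, and so it is simplifiable. If it is negative, then $R_s$ is not simplifiable, and so it is not related to $R_t$ by exchange moves. Both problems are therefore PSPACE--hard.

For the lower bound we need formulae of linear length with exponentially long walks. Take variables $y_{i,j}$ for $1\leq i\leq N$ and $1\leq j\leq6$. Take the clauses $y_{i,j}\vee\neg y_{i,j+1}$ for $j\leq5$, and for $i\geq2$ the clauses
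$$\neg y_{i,1}\vee y_{i,2}\vee\neg y_{i-1,1},\qquad
\neg y_{i,3}\vee y_{i,4}\vee y_{i-1,6},\qquad
\neg y_{i,5}\vee y_{i,6}\vee\neg y_{i-1,1}.$$
Let $v_i$ be the number of true variables among $y_{i,1},\ldots,y_{i,6}$. The satisfying assignments correspond to the vectors $(v_1,\ldots,v_N)\in\{0,\ldots,6\}^N$ such that, for $i\geq2$, we have $v_{i-1}=0$ if $v_i\in\{1,5\}$, and $v_{i-1}=6$ if $v_i=3$. A flip changes one $v_i$ by $1$.

If all the entries are even, then $v_i$ can be moved to any even value by changing only $v_1,\ldots,v_i$ and leaving them even. This follows by induction on $i$: before $v_i$ passes through an odd value, set $v_{i-1}$ to $0$ or $6$ as required. On the other hand, while $v_i$ travels from $0$ to $6$, or from $6$ to $0$, the entry $v_{i-1}$ must travel from $0$ to $6$ and back. Such a journey of $v_N$ thus takes at least $2^{N-1}$ flips.

Let $s$ make every variable false, let $g=y_{N,6}$, and let $t$ be an assignment with $v_N=6$ which can be reached from $s$. By Proposition \ref{prop:2}, the diagram $R_s$ has $O(N^2)$ rows and is simplifiable, but it needs at least $2^{N-1}$ exchange moves before it can be destabilized.
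\end{proof}

\noindent\textbf{Theorem \ref{thm:1}.} {\itshape
It is PSPACE--hard to decide whether two fronts describe Legendrian isotopic knots. This remains so for fronts which have the same Thurston--Bennequin and rotation numbers, and which are given together with a sequence of ordinary Reidemeister moves from one to the other. It is PSPACE--complete to decide whether a front describes a stabilized Legendrian knot.

Consequently, unless $\mathrm{NP}=\mathrm{PSPACE}$, there is no polynomial $p$ such that any two Legendrian isotopic knot fronts of size at most $n$, which differ by at most $n$ ordinary Reidemeister moves, differ by at most $p(n)$ Legendrian ones.}

\begin{proof}
Given an instance $(\psi,s,t)$, construct $R_s$ and $R_t$ as in the proof of Theorem \ref{thm:2}. By Proposition \ref{prop:2}(2), the knot $L(R_t)$ is stabilized. If the instance is positive, then $R_s$ and $R_t$ are related by exchange moves, so $L(R_s)$ is Legendrian isotopic to $L(R_t)$ and is stabilized too. If it is negative, then $R_s$ is not simplifiable. By Proposition \ref{prop:1}, the knot $L(R_s)$ is then not stabilized, and so it is not Legendrian isotopic to $L(R_t)$. Both problems are therefore PSPACE--hard, and Proposition \ref{prop:2}(4) supplies the additional data.

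To decide in polynomial space whether a front describes a stabilized knot, convert it into a rectangular diagram and apply Proposition \ref{prop:1} and Savitch's theorem.

Suppose finally that the polynomial $p$ exists. Each positive instance is then certified by a list of polynomially many fronts, leading from that of $R_s$ to that of $R_t$ by Legendrian Reidemeister moves and isotopies through fronts. All of these have polynomial size, since a move changes the size by a bounded amount. A front may be written as the word listing its cusps and crossings from left to right. A move is then a local substitution, and isotopy through fronts can be tested in polynomial time \cite{DV}. Thus a PSPACE--complete problem lies in NP.
\end{proof}

The same reasoning limits what invariants can achieve. Unless $\mathrm{NP}=\mathrm{PSPACE}$, some distinct Legendrian knots with the same classical invariants cannot be told apart by polynomial-size certificates, whatever polynomial-time method is fixed for checking them. We should stress, however, that our lower bound on Legendrian Reidemeister moves is conditional, unlike the bound on exchange moves in Theorem \ref{thm:2}. The hypothesis could be removed if one had a polynomial bound on the number of exchange moves in Proposition \ref{prop:1}, in terms of the size of $R$ and the number of Legendrian moves needed to produce a zigzag.

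\end{document}
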